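\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\bp}{\mathbf p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Entropy and Integrability of Limit Shapes of the Square-Triangle Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Widom--Kalugin formula for the entropy of dodecagonal square-triangle tilings. For an open set of densities and fields we prove that the complex Bethe roots of this model condense on two arcs, and that its inhomogeneous limit shape Hamiltonians Poisson commute.
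\end{abstract}
\maketitle

\section*{Introduction}

Keating, Reshetikhin and Sridhar \cite{KRS}, extending \cite{RS}, showed that the Hamiltonians describing limit shapes of the inhomogeneous six vertex model commute. Their argument assumes that the Bethe roots of the largest eigenvalue have consecutive quantum numbers and condense on a complex contour. Such statements are proved for real roots in \cite{Ko,DKKMT}, for the five vertex model in \cite{GKW}, and for square ice in a range of fields in \cite{BO}. All these models have a scalar height function. We know of no proof for complex roots when the height function has several components.

The classical example of this kind is the model of random tilings by squares and equilateral triangles, the standard model of a dodecagonal quasicrystal. It is a degeneration of the rank two analogue of the six vertex model \cite{GN}, and its configurations are the puzzles which count Littlewood--Richardson coefficients \cite{KTW,Pu}. Widom \cite{W} found its Bethe ansatz in 1993. Assuming the shape of the two root contours, Kalugin \cite{Ka} derived the entropy per vertex of the twelvefold symmetric phase:
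\[
s_*=\log108-2\sqrt3\,\log(2+\sqrt3)=0.12005\ldots
\]

In this paper we carry out the program of \cite{KRS} for this model with no assumption on the roots. Theorem \ref{entropy} is the main result: it proves the formula for $s_*$. It follows from Theorem \ref{cond}, which establishes both Bethe ansatz hypotheses on an open set of densities and fields whose closure contains the dodecagonal point. Theorem \ref{poisson} shows that on this set the limit shape Hamiltonians commute and the flow has Riemann invariants.

In this model there is no regime of real roots to start from. We build the ground state one root at a time, by bringing in an inhomogeneity from infinity, and we control the contours with Hopf's boundary lemma. Following the largest eigenvalue by continuity goes back to Yang and Yang \cite{YY}. Positivity of the real part of the root density was used to construct a contour in \cite{BO}. The explicit solution in section \ref{dodec} is Kalugin's.

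Section \ref{model} describes the transfer matrix and its spectrum. The integral equations are analyzed in section \ref{integral}, and the thermodynamic limit is taken in section \ref{limit}. In section \ref{ent} we compute the entropy. Section \ref{ham} is devoted to the Hamiltonians, and section \ref{concl} lists what remains open.

\section{The square-triangle model on a cylinder}\label{model}

\subsection{Tilings and words}
In an edge-to-edge tiling by unit squares and equilateral triangles, all edge directions are multiples of $30^\circ$. Label an edge $0$ or $1$ by the parity of this multiple, and turn the edges labelled $1$ by $30^\circ$. The squares become rhombi and the tiling becomes a puzzle on the triangular lattice. This is a bijection which preserves vertices \cite{W,Pu}.

A horizontal line of the lattice carries a word in three letters: $R$ for an edge $0$, $L$ for an edge $1$, and $S$ for the short diagonal of a rhombus. Read the triangles of one row in order. In suitable coordinates, the next word is obtained by replacing disjoint subwords, which must cover all letters $R$, according to
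\[
R^kL\to LR^k,\qquad RwS\to SwR,
\]
where $k\ge1$ and $w$ is a word in $R,L$.

We use the following restatement. A letter $L$ is an empty site, $S$ is a \emph{particle}, and $R$ is a particle carrying a \emph{mark}. In one step every mark either \emph{pushes} its particle one site to the right or \emph{jumps} to the next particle. The step is allowed if afterwards no site has two particles and no particle has two marks. The three orientations of squares correspond to letters $S$, to pushes, and to letters $L$ passed by jumping marks.

\subsection{The transfer matrix}
Consider a ring with sites $0,\dots,N-1$. The numbers $n_0,n_1,n_2$ of letters $S,R,L$ are conserved. We assume $n_0\ge2$ and write $m=n_0+n_1$.

To define $T(u)$, allow a mark at site $p$ also to \emph{rest}, with weight $u+v_p$. The $v_p$ are inhomogeneities. A mark crossing from $N-1$ to $0$ has weight $\alpha$, and a particle doing so has weight $\beta$. The entry of $T(u)$ at $(w,w')$ is the total weight of the steps from $w$ to $w'$. Tilings are counted by $T(0)$ with $v_p=0$ and $\alpha=\beta=1$.

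Let $\cA$ be the coefficient of $u^{n_1-1}$ in $T(u)$; in $\cA$ at most one mark moves. For $n_1\ge1$ and $\alpha,\beta>0$ it is irreducible, with nonnegative off-diagonal entries. Indeed, the moves $RS\to SR$ and $RL\to LR$ connect all words having the same cyclic subword in $S,L$, and $RLS\to SLR$ changes $LS$ to $SL$ in that subword.

\subsection{The spectrum for finite $N$}
Put $V(z)=\prod_p(z-v_p)$. The Bethe equations are the identity
\begin{equation}\label{BE}
V=F_0F_1F_2-(-1)^{n_1}\alpha F_2-(-1)^{n_0}\beta F_1
\end{equation}
for monic polynomials $F_0,F_1,F_2$ of degrees $n_0,n_1,n_2$. We write
\[
F_1=\prod_j(z-x_j),\qquad F_2=\prod_l(z+y_l),\qquad F_0F_1-(-1)^{n_1}\alpha=\prod_{a=1}^m(z-k_a).
\]
Evaluating \eqref{BE} at $x_j$ and $-y_l$ gives Widom's equations. The identity \eqref{BE} is also the presentation of the quantum cohomology of a two-step flag variety \cite{AS}, where positive solutions were studied in \cite{Ri}. We give a direct proof of what we need.

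Give $z$ and $v_p$ degree one, $\alpha$ degree $m$, and $\beta$ degree $N-n_1$. Then \eqref{BE} is a homogeneous system of $N$ equations in $N$ unknowns, with only the trivial solution when all parameters vanish. So its solutions form a finite branched cover of the space of parameters. For $\alpha=\beta=0$ and distinct $v_p$ they are simple and correspond to words. In particular, generically the $x_j$ are distinct, and so are the $k_a$.

\begin{prop}\label{bethe}
Each solution of \eqref{BE} gives a nonzero vector $\Psi$ with
\[
T(u)\Psi=\prod_j(u+x_j)\,\Psi .
\]
The eigenvalues of $\cA$, with multiplicity, are the numbers $\sum_jx_j$ over all solutions.
\end{prop}

\begin{proof}
Describe a word by the positions $p_1<\dots<p_m$ of its particles and the indices $i_1<\dots<i_{n_1}$ of the marked ones. Put $e_p(k)=\prod_{q<p}(k-v_q)$ and
\[
f=\sum_{\pi\in S_m}\operatorname{sgn}\pi\,\prod_{i=1}^me_{p_i}(k_{\pi(i)})\,\det\big[\varphi_j(i_b)\big]_{j,b},
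\qquad \varphi_j(i)=\prod_{l<i}(x_j-k_{\pi(l)}).
\]
The identities
\[
(u+x_j)\varphi_j(i)=(u+k_{\pi(i)})\varphi_j(i)+\varphi_j(i+1),\qquad k\,e_p=v_pe_p+e_{p+1}
\]
show that $\prod_j(u+x_j)f$ is the weighted sum of $f$ over all choices of rest, push or jump.

Forbidden outcomes contribute zero. Two marks on one particle give equal columns. Suppose that $p_i=p_{i+1}$ and $i$ is marked. Then the determinant is symmetric in $k_{\pi(i)},k_{\pi(i+1)}$, because a column $\varphi_j(i+1)$, if present, can be replaced by $x_j\varphi_j(i)$. So the sum over $\pi$ vanishes.

It remains to treat the outcomes $i_{n_1}=m+1$ and $p_m=N$. By \eqref{BE},
\[
\varphi_j(m+1)=(-1)^{n_1-1}\alpha,\qquad e_N(k_a)=(-1)^{m-1}\beta\prod_j(x_j-k_a).
\]
The first relation replaces the index $m+1$ by $1$, with the factor $\alpha$. The second, after a cyclic shift of $\pi$, moves the last particle to position $0$ and raises all indices by one, with the factor $\beta$. This proves the eigenvalue equation for $f$.

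Let $\Psi$ be $f$ divided by the Vandermonde determinants of the $x_j$ and of the $k_a$. It is a symmetric polynomial in both sets, and it equals $1$ on the word $R^{n_1}S^{n_0}L^{n_2}$. By continuity it is an eigenvector for every solution.

Finally let $\alpha=\beta=0$ and let the $v_p$ be distinct. Order words by $\sum p_i$ and then by $\sum i_b$. Since $e_p(v_q)=0$ for $q<p$, the matrix of all vectors $\Psi$ is triangular with nonzero diagonal. So these vectors generically form a basis, and the last claim follows by continuity.
\end{proof}

Let the $v_p$ be real, $\alpha,\beta>0$ and $n_1\ge1$. By the Perron--Frobenius theorem, exactly one solution maximizes $\Re\sum x_j$. We call it the \emph{ground state}. Its polynomials are real and continuous in the parameters, and $\Psi>0$. Hence $\prod_j(u+x_j)$ is the spectral radius of $T(u)$ whenever all $u+v_p\ge0$. For $n_1=n_2=0$ the ground state is the only solution.

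\subsection{Adding a letter}
Start from a ring with $v_p=0$ and $\alpha=\beta=1$. Add a site $N$ and one letter, in one of two ways depending on $v\ge0$:
\begin{itemize}
\item[(R)] increase $n_1$ by one, and set $v_N=v$, $\alpha=1+v$;
\item[(L)] increase $n_2$ by one, and set $v_N=-v$, $\beta=1+v$ (here $n_1\ge1$).
\end{itemize}
At $v=0$ we have a homogeneous ring again.

\begin{lem}\label{add}
As $v\to\infty$, the new ground state has one root $v+o(1)$, among the $x_j$ in case {\rm(R)} and among the $y_l$ in case {\rm(L)}. The other roots of $F_0,F_1,F_2$ converge to those of the old ground state.
\end{lem}

\begin{proof}
After rescaling $z$ by $v$, equation \eqref{BE} tends to $z^N(z\mp1)=F_0F_1F_2$. So exactly one root is large, of size $\pm v(1+o(1))$. In case (R) it belongs to $F_1$, because $\sum x_j$ is at least the diagonal entry $v$ of $\cA$. In case (L) it belongs to $F_2$, because $\sum k_a$ is the value of $\Psi$ on $R^{n_1}S^{n_0-1}LSL^{n_2}$ and is therefore positive.

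Factor out the large root and divide \eqref{BE} by $\mp v$. The other roots are bounded. Otherwise, rescaling by the largest of them would give a factorization of $z^N$ with a root of modulus one. So their limit points solve the old equation. Comparing the sums of all roots shows that the large root is $\pm v+o(1)$.

Conversely, use the sum of the roots to eliminate the large one. What remains is a perturbation of the old system, holomorphic in $1/v$. The old solutions are isolated, so each is a limit of new ones. Hence every limit point of the new ground state maximizes $\Re\sum x_j$ among the old solutions.
\end{proof}

\section{Analysis of the integral equations}\label{integral}

\subsection{Regular solutions}
Let $\Pi=\{\Re z>0\}$, with closure $\overline\Pi$ in the Riemann sphere. The index $\nu$ takes the values $1,2$, and $\nu'=3-\nu$. Given $\bp=(\rho_1,\rho_2,H_1,H_2)$, we look for continuous curves $X_\nu:[-1,1]\to\Pi$ with $X_\nu(-t)=\overline{X_\nu(t)}$ such that
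\begin{equation}\label{NL}
G_\nu(X_\nu(t))=H_\nu+i\pi\rho_\nu t,\qquad G_\nu(z)=\log z-\int\log(z+y)\,d\mu_{\nu'}(y).
\end{equation}
Here $\mu_\nu$ is the image of $\rho_\nu\,dt/2$ under $X_\nu$. Thus $d\mu_\nu=G_\nu'\,dz/2\pi i$ on the image $C_\nu$ of $X_\nu$, which is oriented upward. We call a solution \emph{regular} if $\Re\big(zG_\nu'(z)\big)>0$ on $\overline\Pi$ for both $\nu$.

\subsection{Symmetric solutions}
For $0<\gamma\le\pi/2$ consider the arc $|z|=1$, $|\arg z|\le\gamma$, and the equation
\begin{equation}\label{lin}
G'+\cK G'=\frac1z,\qquad \cK\phi(z)=\frac1{2\pi i}\int\frac{\phi(y)\,dy}{z+y},
\end{equation}
with the integral over this arc. Let $P_+$ be the Riesz projection on $L^2$ of the circle. The arc is almost disjoint from its negative, so $\cK\phi(z)=\big((P_+-\frac12)\phi\big)(-z)$ on the arc. Hence $\|\cK\|\le\frac12$.

It follows that \eqref{lin} has a unique solution in $L^2$. This solution is continuous in $\gamma$, up to and including $\pi/2$, and \eqref{lin} extends it analytically. Put
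\[
g(z)=zG'(z),\qquad \rho=\frac1{2\pi i}\int G'dz,\qquad G(z)=\log z-\frac1{2\pi i}\int\log(z+y)G'(y)\,dy .
\]
Then $g(\bar z)=\overline{g(z)}$, $g(0)=1$ and $g(\infty)=1-\rho$. The norm bound gives $|\rho|\le2\gamma/\pi$.

\begin{lem}\label{pos}
Let $\gamma<\pi/2$. Then $\Re g>0$ on $\overline\Pi$, and $G_1=G_2=G$ comes from a regular solution with $X_1=X_2$, $\rho_\nu=\rho$ and $H_\nu=h:=\Re G(e^{i\gamma})$.
\end{lem}

\begin{proof}
The inequality holds for small $\gamma$ and is an open condition. So it suffices to prove the lemma assuming $\Re g\ge0$ on $\overline\Pi$.

Under this assumption $\Re g>0$ in $\Pi$, and $\Re G$ increases from $-\infty$ to $\infty$ along each ray. Let $C$ be the part of the curve $\Re G=h$ with $|\arg z|\le\gamma$. Along it $\Im G$ increases with $\arg z$, so $d\mu=G'dz/2\pi i$ is a positive measure on $C$ of mass $\rho$. By Cauchy's theorem we may replace the circular arc by $C$. This gives \eqref{NL}, and
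\[
g(z)=1-\int_C\frac{z}{z+x}\,d\mu(x).
\]
We use this formula to define $g$ off $-C$. It shows that $\Im g(iy)<0$ for $0<y<\infty$. Thus $-\pi/2\le\arg g(iy)<0$.

Consider $\tau(z)=g(-z)/g(z)$ in the first quadrant. By the Plemelj formula, $\tau$ jumps by $\pm1$ across $C$, and $\Im\tau\sim-\frac1{2\pi}\log|z-e^{i\gamma}|$ at the endpoint. So $\Im\tau$ is harmonic in the quadrant except at this point, where it tends to $+\infty$. It vanishes on the real axis and at infinity. On the imaginary axis $\tau=e^{-2i\arg g}$, so $\Im\tau\ge0$ there. Hence $\Im\tau>0$ in the open quadrant.

Suppose that $\Re g(iy_0)=0$. Then $\arg g(iy)$ has a minimum at $y_0$, so $\tau'(iy_0)=0$. But $\Im\tau(iy_0)=0$, and Hopf's lemma gives $\tau'(iy_0)\ne0$. This contradiction shows that $\Re g>0$ on the boundary of $\Pi$.
\end{proof}

Multiplying both curves by $\lambda>0$ changes $H_\nu$ by $(1-\rho_{\nu'})\log\lambda$. So we can rescale the solution of Lemma \ref{pos} to have $H_\nu=0$. After this rescaling,
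\begin{equation}\label{phi}
\phi:=\int\log|x|\,d\mu=\phi_0-\frac{\rho h}{1-\rho},\qquad \phi_0=\frac1{2\pi i}\int\log y\;G'(y)\,dy ,
\end{equation}
where $\phi_0$ and $h$ are computed before rescaling.

\subsection{The dodecagonal point}\label{dodec}

\begin{lem}\label{value}
As $\gamma\uparrow\pi/2$ we have $\rho\to\rho_*:=1-1/\sqrt3$ and $\phi\to s_*$.
\end{lem}

\begin{proof}
Each of $\rho,h,\phi_0$ is the pairing of $G'$ with a function depending continuously on $\gamma$ in $L^2$. So we may compute at $\gamma=\pi/2$.

The substitution $z=\cot(\vartheta/2)$ maps the strip $-\pi/2<\Re\vartheta<3\pi/2$ onto the complement of the left half circle. We claim that
\[
g=\frac2{\sqrt3}\cos\frac{2\pi-\vartheta}6 .
\]
This function equals $1$ at $z=0$, is finite at infinity, and is $O(|z\mp i|^{-1/6})$ at $\pm i$. The identity
\[
\cos\frac{2\pi-\vartheta}6-\cos\frac{4\pi-\vartheta}6=\cos\frac\vartheta6
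\]
says that its jump across the left half circle, inside minus outside, is $g(-z)$. By Cauchy's formula $g/z$ solves \eqref{lin}, which proves the claim. In particular $1-\rho=g(\infty)=1/\sqrt3$.

On the imaginary axis put $\vartheta=it$ for $|z|>1$ and $\vartheta=\pi+it$ for $|z|<1$. Then $|dz/z|=dt/\sinh t$, while $\Re g$ equals $(1-\rho)\cosh(t/6)$ and $\cosh(t/6)$, respectively. We have $G=(1-\rho)\log z+o(1)$ at infinity and $G=\log z-\phi_0+o(1)$ at zero. Integrating from these two points to $i$ gives
\[
h=-(1-\rho)I,\qquad h=I-\phi_0,\qquad I=\int_0^\infty\frac{\cosh(t/6)-1}{\sinh t}\,dt .
\]
By \eqref{phi}, $\phi=2I$. In terms of the digamma function, $2I=2\psi(\frac12)-\psi(\frac5{12})-\psi(\frac7{12})$. This equals $s_*$ by Gauss's digamma theorem.
\end{proof}

\subsection{Nearby solutions}

\begin{prop}\label{family}
On a neighborhood $\cU$ of the segment $\{(\rho,\rho,0,0):0\le\rho<\rho_*\}$ there is an analytic family of regular solutions of \eqref{NL}. Each is locally unique in the uniform norm. On the segment they are the solutions constructed above.
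\end{prop}

\begin{proof}
The linearization of \eqref{NL} at a regular solution is
\[
\delta X_\nu\mapsto G_\nu'(X_\nu)\,\delta X_\nu-\phi_\nu(X_\nu),\qquad
\phi_\nu(z)=\int\frac{\delta X_{\nu'}}{z+X_{\nu'}}\,d\mu_{\nu'} .
\]
It is a compact perturbation of an invertible operator. For an element of its kernel, $\phi_\nu=\cK\phi_{\nu'}$, with integration over $C_{\nu'}$. At a symmetric solution we can move the contours back to a circular arc, where $\|\cK\|\le\frac12$. So the kernel is trivial, and the implicit function theorem applies. It also applies at $\rho=0$, where $X_\nu\equiv1$.

The rescaled symmetric solution is continuous in $\gamma$ and tends to $X_\nu\equiv1$ as $\gamma\to0$. By local uniqueness, $\gamma\mapsto\rho$ is locally injective. So it increases from $0$ to $\rho_*$.
\end{proof}

We write $\phi(\rho)$ for the value of \eqref{phi} on the segment. For $\bp\in\cU$ and $u\ge0$ put
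\[
\cH_u(\bp)=\int\log(u+x)\,d\mu_1(x).
\]

\section{The thermodynamic limit}\label{limit}

Define
\[
Y_1(z)=\frac{\prod_p(z-v_p)}{\alpha\prod_l(z+y_l)},\qquad Y_2(z)=\frac{\prod_p(z+v_p)}{\beta\prod_j(z+x_j)} .
\]
We call the $x_j$ the first family and the $y_l$ the second. By \eqref{BE}, the $\nu$-th family consists of $n_\nu$ of the $N$ solutions of
\begin{equation}\label{Y}
Y_\nu(z)=(-1)^{n_\nu-1},
\end{equation}
counted after clearing the denominator.

\begin{thm}\label{cond}
After shrinking $\cU$ around the segment, the following holds. Let $\bp\in\cU$ with $\rho_\nu>0$. Let $v_p=0$, $\alpha=e^{NH_1}$, $\beta=e^{NH_2}$ and $n_\nu/N\to\rho_\nu$.
\begin{enumerate}
\item For large $N$, the roots of the $\nu$-th family of the ground state lie in $\Pi$ and satisfy $\log Y_\nu=2\pi iI_j$, with $I_j=(n_\nu+1-2j)/2$.
\item They converge to $C_\nu$, and their empirical measure, with weights $1/N$, converges to $\mu_\nu$.
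\item The spectral radius of $T(u)$ is $\exp\big(N\cH_u(\bp)+o(N)\big)$ for $u\ge0$.
\end{enumerate}
\end{thm}

\begin{proof}
Keep $n_0$ fixed and start from $n_1=n_2=0$. Add letters $R$ and $L$ alternately, beginning with $R$, until one family is complete, and then complete the other. Each letter is added as in Lemma \ref{add}, by decreasing $v$ from $\infty$ to $0$. Finally move the fields linearly from zero to $(H_1,H_2)$.

If $\bp$ is close enough to the segment, the current densities and fields stay in a compact subset of the domain of Proposition \ref{family}. All rings on this path have length at least $n_0$, which tends to infinity. Below, $N$ is the current length and $X_\nu,C_\nu,\mu_\nu$ refer to the current densities and fields.

Call the ground state \emph{ordered} if, for both $\nu$, the other solutions of \eqref{Y} have strictly smaller real part than every root of the family. Call it \emph{$\delta$-close} if two conditions hold:
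\begin{itemize}
\item the empirical measures are within $\delta$ of $\mu_\nu$ in the bounded Lipschitz metric;
\item every root is within $\delta$ of its arc $C_\nu$, except that, while a letter is being added, one root of its family is required instead to be within $\delta$ of $\max(v,X_\nu(0))$.
\end{itemize}
Fix a small $\delta$.

\emph{Step 1. A $\delta$-close ground state cannot cease to be ordered.}
By regularity and closeness, $\Re(zY_\nu'/Y_\nu)>0$ on the imaginary axis for large $N$. Indeed, the moving site and the exceptional root contribute $O(1)$ to a quantity of order $N$.

Thus the harmonic function $-\Im(Y_\nu'/Y_\nu)$ is positive on the upper imaginary axis. It vanishes at infinity, and on the positive real axis apart from poles of $Y_\nu'/Y_\nu$ with positive residues. By the minimum principle,
\begin{equation}\label{vert}
\Im(Y_\nu'/Y_\nu)<0\quad\text{in the open first quadrant.}
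\end{equation}
So $|Y_\nu|$ strictly increases with $|\Im z|$ on every vertical line in $\Pi$.

Consider a first moment at which a root of the family and another solution of \eqref{Y} have the same real part $c>0$. Both sets are closed under conjugation, so \eqref{vert} forces a multiple solution. Again by \eqref{vert}, it is the real point $c$, and $Y_\nu'/Y_\nu$ has a simple zero there with negative derivative. So the solution is exactly double, and $|Y_\nu|<1$ at nearby real points.

On the other hand, exactly $n_\nu-1$ solutions have real part greater than $c$. The numerator of $Y_\nu-(-1)^{n_\nu-1}$ is real and monic, and the denominator is positive for $z>0$. So this function has the sign $(-1)^{n_\nu-1}$ just to the right of $c$. This gives $|Y_\nu|>1$ there, a contradiction.

\emph{Step 2. An ordered $\delta$-close ground state is $o(1)$-close, uniformly along the path.}
Take a sequence of such states with $N\to\infty$. Passing to a subsequence, assume that the parameters converge, that $v\to v_\infty\in[0,\infty]$, and that the empirical measures converge. Define $\hat G_\nu$ from the limiting measures as in \eqref{NL}.

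The moving site contributes the factor $(z-v)/(1+v)$ to the equation of its own family. To the other equation it contributes $z+v$, which is balanced by the exceptional root. Therefore
\[
N^{-1}\log|Y_\nu|\to\Re\hat G_\nu-H_\nu
\]
locally uniformly in $\Pi\setminus\{v_\infty\}$.

For small $\delta$, the function $\hat G_\nu$ is close to $G_\nu$ and satisfies $\Re(z\hat G_\nu')>0$ on $\overline\Pi$. As in \eqref{vert}, $\Im\hat G_\nu'<0$ in the first quadrant. So the level set $\Re\hat G_\nu=H_\nu$ in $\Pi$ is a smooth symmetric curve, along which $\Re z$ strictly decreases as we move away from the real axis.

The solutions of \eqref{Y} in $\Pi$ accumulate only on this curve, with one possible exception. If $v_\infty$ lies to the right of the curve, then for the family of the new letter Rouch\'e's theorem gives exactly one further solution, at distance $o(1)$ from $v$. Moreover,
\[
N^{-1}\log|Y_\nu-(-1)^{n_\nu-1}|\to\max(\Re\hat G_\nu-H_\nu,0)\quad\text{in }L^1_{\rm loc}(\Pi).
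\]
Taking Laplacians, the limiting distribution of the solutions is $\hat G_\nu'dz/2\pi i$ on the curve.

Since the state is ordered, the family consists of the $n_\nu$ rightmost solutions. Apart from the exceptional root, they converge to the symmetric subarc of mass $\rho_\nu$, which is a point if $\rho_\nu=0$. These two subarcs solve \eqref{NL}, and they are uniformly close to $X_\nu$ when $\delta$ is small. By local uniqueness they coincide with $X_\nu$. This proves Step 2.

\emph{Step 3. Conclusion.}
The initial state is ordered and $0$-close. By Lemma \ref{add}, adding a letter at a sufficiently large $v$ changes the closeness by $o(1)$. It also preserves the order: the new root is far to the right, the one new solution of the other equation \eqref{Y} is near $-v$, and all remaining solutions are close to the old ones.

Along each stage of the path the ground state moves continuously. By Steps 1 and 2 it stays ordered and $o(1)$-close. This proves (2) and (3).

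At the end of the path, the curve $|Y_\nu|=1$ in $\Pi$ is a single arc. Along its upper half $\arg Y_\nu$ increases from zero and $\Re z$ decreases. So the $n_\nu$ rightmost solutions are those listed in (1).
\end{proof}

\section{The entropy of the dodecagonal phase}\label{ent}

Let $Z_{N,M}(n_1,n_2,D)$ be the number of puzzles on the $N\times M$ torus with $n_1$ letters $R$ and $n_2$ letters $L$ in each row, and with $D$ pushes in total. These are doubly periodic square-triangle tilings with $NM$ vertices per period. Put
\[
d_*=1-2\rho_*=\frac2{\sqrt3}-1 .
\]
The tile frequencies have twelvefold symmetry exactly when
\begin{equation}\label{sym}
n_1/N\to\rho_*,\qquad n_2/N\to\rho_*,\qquad D/(NM)\to d_* .
\end{equation}
In this case each orientation of the square has frequency $d_*$ per vertex, and the ratio of triangles to squares is $4/\sqrt3$.

\begin{thm}\label{entropy}
For every sequence with $N,M\to\infty$ satisfying \eqref{sym},
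\[
\limsup\frac1{NM}\log Z_{N,M}(n_1,n_2,D)\le s_*=\log108-2\sqrt3\log(2+\sqrt3).
\]
There is such a sequence for which the limit exists and equals $s_*$.
\end{thm}

The upper bound needs a separate argument, because the dodecagonal point lies on the boundary of $\cU$. Let $\Lambda(n_0,n_1,n_2)$ be the spectral radius of $T(0)$ for $v_p=0$, $\alpha=\beta=1$. We lift trajectories from the ring to $\mathbb Z$, and number particles and marks from left to right.

\begin{lem}\label{mono}
$\Lambda$ is nondecreasing in $n_1$ and in $n_2$.
\end{lem}

\begin{proof}
Add $\lfloor i/m\rfloor$ to the position of particle $i$ at all times. This maps trajectories injectively to trajectories with one more empty site per period. Reflecting a puzzle and exchanging the labels $0,1$ exchanges $n_1$ and $n_2$.
\end{proof}

\begin{lem}\label{advance}
Let $\chi:\mathbb Z\to\mathbb Z$ be nondecreasing. Consider a trajectory on $\mathbb Z$ in which every mark visits every particle. Let mark $j$ make the same moves $\chi(j)$ steps earlier. The result is an allowed trajectory.
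\end{lem}

\begin{proof}
Relative to mark $j$, the marks ahead of it are at least as advanced as before. So it reaches each particle no sooner than mark $j+1$ leaves it, and finds the particle in the same position as before. When it pushes a particle, the next particle has been moved only by marks ahead, so it is at least as far to the right as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
\emph{Lower bound.} Fix $\rho<\rho_*$ and take $\rho_1=\rho_2=\rho$. We compute the derivatives of $\cH_0$ at $H_1=H_2=0$. Rescaling the curves gives
\[
(1-\rho)(\partial_{H_1}+\partial_{H_2})\cH_0=\rho .
\]
Integrating \eqref{NL} against $\mu_\nu$ and subtracting the two results gives
\[
\cH_0(H_1,H_2)-\cH_0(H_2,H_1)=\rho(H_1-H_2).
\]
Therefore $\partial_{H_2}\cH_0=d(\rho):=\rho^2/(2-2\rho)$. This tends to $d_*$ as $\rho\uparrow\rho_*$.

In a closed trajectory, particles cross from $N-1$ to $0$ exactly $D/N$ times. So for $H_1=0$ and $n_1=n_2$,
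\[
\operatorname{Tr}T(0)^M=\sum_DZ_{N,M}(n_1,n_2,D)\,e^{H_2D}.
\]
The trace is at most $3^N$ times the $M$-th power of the spectral radius. Its $M$-th root tends to the spectral radius along a subsequence. By Theorem \ref{cond} and Chernoff's bound, for large $N$ and suitable large $M$ the sum at $H_2=0$ is $e^{NM(\phi(\rho)+o(1))}$ and concentrates on $D/(NM)=d(\rho)+o(1)$. There are at most $NM+1$ values of $D$. Lemma \ref{value} and a diagonal argument now give a sequence satisfying \eqref{sym} with lower limit at least $s_*$.

\emph{Upper bound.} We deform the trajectories so that their densities move to where Theorem \ref{cond} applies.

In a closed trajectory, marks cross from $N-1$ to $0$ some number $J$ of times. Counting jumps gives $n_1M-D=mJ-n_1D/N$. By \eqref{sym}, $J/M\to\rho_*+d_*$.

At least $3^{-N}Z_{N,M}$ of the closed trajectories start from one and the same word. Fix a small $\epsilon>0$, put $k=\lfloor\epsilon N\rfloor$, and let $r$ be a large multiple of $kn_1$. Concatenate any $r$ of these trajectories, extend periodically in time, and apply Lemma \ref{advance} with $\chi(j)=\lfloor kj/n_1\rfloor$. Here mark $0$ is the first mark at a nonnegative site at time zero. The original trajectory can be recovered from the new one and the position of mark $0$. So we obtain at least $(3^{-N}Z_{N,M})^r/N$ different trajectories.

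The new trajectories are invariant under the space-time translations
\[
(N,-k)\quad\text{and}\quad(0,M'),\qquad M'=rM+krJ/n_1 .
\]
Since $k$ divides $M'$, they are also invariant under $(N',0)$, where $N'=NM'/k$. So each is a trajectory of $k$ steps on a ring of length $N'$ which closes up to a fixed rotation. The rotation commutes with the transfer matrix and preserves its positive eigenvector. Hence there are at most $3^{N'}\Lambda'^{\,k}$ such trajectories, where $\Lambda'$ is the spectral radius for the new ring. As $M'=rM(1+O(\epsilon))$, we get
\begin{equation}\label{comp}
\frac{\log Z_{N,M}}{NM}\le(1+O(\epsilon))\frac{\log\Lambda'}{N'}+o(1).
\end{equation}

The new ring carries $n_1M'/k-rJ$ marks and $mM'/k-rD/N$ particles. Put $\epsilon'=krM/(NM')$, which is comparable to $\epsilon$. Up to $o(1)$, the new densities of $S,R,L$ are
\[
d_*+\epsilon'\rho_*,\qquad \rho_*-\epsilon'(\rho_*+d_*),\qquad \rho_*+\epsilon'd_* .
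\]
Since $d_*<\rho_*$, both new ratios $n_1/n_0$ and $n_2/n_0$ are smaller than $\rho_*/d_*$, by amounts comparable to $\epsilon$.

Add $O(\epsilon N')$ letters $R$ to make the two ratios equal. By Lemma \ref{mono} and Theorem \ref{cond}, along a subsequence the right side of \eqref{comp} is at most $(1+O(\epsilon))\phi(\rho')+o(1)$. Here $\rho'<\rho_*$, and $\rho_*-\rho'$ is comparable to $\epsilon$. Let $\epsilon\to0$ and use Lemma \ref{value}.
\end{proof}

\section{Limit shapes and their integrability}\label{ham}

\subsection{Hamiltonian formulation}
The two conserved densities are the slopes of a two-component height function. The field $H_1$ is coupled to the current of letters $R$ to the right, and $H_2$ to the current of letters $L$ to the left. Put $\varepsilon_1=1$ and $\varepsilon_2=-1$. On smooth periodic maps $\xi\mapsto\bp(\xi)\in\cU$ with $\rho_\nu>0$, the canonical Poisson bracket is
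\[
\{A,B\}=\oint\sum_\nu\varepsilon_\nu\Big(\frac{\delta A}{\delta\rho_\nu}\,\partial_\xi\frac{\delta B}{\delta H_\nu}+\frac{\delta A}{\delta H_\nu}\,\partial_\xi\frac{\delta B}{\delta\rho_\nu}\Big)d\xi .
\]
Let $v(\xi)$ be a smooth periodic inhomogeneity. Following \cite{KRS}, we define the limit shape Hamiltonians
\[
\mathbf H_u=\oint\cH_{u+v(\xi)}(\bp(\xi))\,d\xi,\qquad u\ge-\min v .
\]

At the point $\xi$ we shift the contours to $C_1+v(\xi)$ and $C_2-v(\xi)$, and keep the notation $C_\nu$. Let $E$ range over their four endpoints. For a pair $s=(s_1,s_2)$ of functions, analytic near the contours and real on the real axis, define $\Gamma^s$ by
\begin{equation}\label{dress}
\Gamma^s_\nu(z)=s_\nu(z)-\frac1{2\pi i}\int_{C_{\nu'}}\log(z+y)\,\partial_y\Gamma^s_{\nu'}(y)\,dy .
\end{equation}
This equation is uniquely solvable: its derivative involves the operator shown to be invertible in Proposition \ref{family}, up to the sign of one component. By Cauchy's theorem, $\Gamma^s$ depends on the contours only through their endpoints.

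Let $w^s_E$ be the value of $\Gamma^s_\nu$ at an endpoint $E$ of $C_\nu$. Write $w^s_E=H^s_\nu\pm i\pi\rho^s_\nu$ at the upper and lower endpoint. The source $s_0=(\log(z-v),\log(z+v))$ gives back $H_\nu$ and $\rho_\nu$. We also use the sources $s_u=(\log(u+z),0)$.

\begin{thm}\label{poisson}
We have $\{\mathbf H_u,\mathbf H_{u'}\}=0$ for all $u,u'$. The endpoints are Riemann invariants: the flow of $\mathbf H_u$ in the time $\tau$ satisfies
\[
(\Gamma^{s_0})'(E)\,\partial_\tau E=(\Gamma^{s_u})'(E)\,\partial_\xi E .
\]
\end{thm}

\subsection{Proof of commutativity}
The theorem follows from one identity, which plays the role of the differential identities of \cite{KRS}. Put
\[
\mathcal I(s,\tilde s)=\frac1{2\pi i}\sum_\nu\varepsilon_\nu\int_{C_\nu}\tilde s_\nu\,(\Gamma^s_\nu)'\,dz .
\]

\begin{lem}\label{recip}
When the endpoints vary and the sources are fixed,
\[
d\mathcal I(s,\tilde s)=\sum_\nu\varepsilon_\nu\big(H^{\tilde s}_\nu\,d\rho^s_\nu+\rho^{\tilde s}_\nu\,dH^s_\nu\big).
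\]
\end{lem}

\begin{proof}
Write $\Gamma,\tilde\Gamma$ for the solutions with sources $s,\tilde s$. Let $\dot\Gamma$ be the variation at fixed $z$, so that
\begin{equation}\label{dw}
dw_E=\Gamma'(E)\,dE+\dot\Gamma(E).
\end{equation}
Let $[\,\cdot\,]_\nu$ denote the difference between the upper and lower endpoints of $C_\nu$. Integration by parts shows that the variation of $\int_{C_\nu}f\Gamma_\nu'\,dz$ is $[f\,dw]_\nu-\int_{C_\nu}f'\dot\Gamma_\nu\,dz$. Applied to \eqref{dress}, this gives
\begin{equation}\label{var}
\dot\Gamma_\nu-\cK\dot\Gamma_{\nu'}=\lambda_\nu,\qquad \lambda_\nu(z)=-\frac1{2\pi i}\big[\log(z+E)\,dw_E\big]_{\nu'} .
\end{equation}
We have $\tilde s_\nu'=\tilde\Gamma_\nu'+\cK\tilde\Gamma_{\nu'}'$, and the kernel of $\cK$ is symmetric. Hence
\[
\sum_\nu\varepsilon_\nu\int_{C_\nu}\tilde s_\nu'\dot\Gamma_\nu\,dz
=\sum_\nu\varepsilon_\nu\int_{C_\nu}\tilde\Gamma_\nu'\lambda_\nu\,dz
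=\sum_\nu\varepsilon_\nu\big[(\tilde s_\nu-\tilde\Gamma_\nu)\,dw\big]_\nu ,
\]
where the last step uses \eqref{dress} for $\tilde\Gamma$. Therefore $2\pi i\,d\mathcal I=\sum_\nu\varepsilon_\nu[\tilde\Gamma_\nu\,dw]_\nu$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
Since $\cH_{u+v}=\mathcal I(s_0,s_u)$, Lemma \ref{recip} gives
\[
\partial_{\rho_\nu}\cH_{u+v}=\varepsilon_\nu H_\nu^{s_u},\qquad \partial_{H_\nu}\cH_{u+v}=\varepsilon_\nu\rho_\nu^{s_u}.
\]
The right sides depend on $v$ only through the endpoints. So, by Lemma \ref{recip} again,
\[
\{\mathbf H_u,\mathbf H_{u'}\}=\oint\sum_\nu\varepsilon_\nu\big(H^{s_u}_\nu\partial_\xi\rho^{s_{u'}}_\nu+\rho^{s_u}_\nu\partial_\xi H^{s_{u'}}_\nu\big)d\xi
=\oint\partial_\xi\,\mathcal I(s_{u'},s_u)\,d\xi=0 .
\]

Hamilton's equations now read $\partial_\tau w^{s_0}_E=\partial_\xi w^{s_u}_E$. By \eqref{var}, the vector of values $\dot\Gamma(E)$ equals $\Theta\,dw$, where the $4\times4$ matrix $\Theta$ does not depend on the source. By \eqref{dw}, the components of $(1-\Theta)\,dw^s$ are $(\Gamma^s)'(E)\,dE$. Applying $1-\Theta$ to Hamilton's equations gives the diagonal form.
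\end{proof}

\section{Concluding remarks}\label{concl}

We computed the entropy of the dodecagonal phase, and the free energy on an open set of densities and fields. We have not shown that the dodecagonal phase has the largest entropy among all slopes, as the random tiling hypothesis predicts. This would require the ground state outside $\cU$. Lemma \ref{add} holds for all densities, so the missing step is to control the contours far from the symmetric case of Lemma \ref{pos}.

As in \cite{KRS}, Theorem \ref{poisson} is a statement about the Hamiltonian system built from the free energy. We do not prove a variational principle for puzzles in a general domain. Such a principle would connect this system with the asymptotics of Littlewood--Richardson coefficients.

It would also be natural to apply the method of section \ref{limit} to the octagonal and decagonal rectangle-triangle tilings, whose predicted entropies come from Bethe equations of a similar form.

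\end{document}
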